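\documentclass[12pt]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\spe}{\operatorname{sp}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\et}{\mathrm{\acute et}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\kb}{\overline{k}}

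\title{The Fontaine--Messing bound is sharp}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

Fix a prime $p$.
We are concerned with $p$-torsion in the cohomology of the two fibres of a smooth projective scheme in mixed characteristic.
Let $K$ be a complete discretely valued field of characteristic zero, with ring of integers $\cO_K$, perfect residue field $k$ of characteristic $p$ and absolute ramification index $e$.
For a smooth proper $\cO_K$-scheme $X$, put
\[
h^j_{\dR}(X)=\dim_k H^j_{\dR}(X_k/k), \qquad h^j_{\et}(X)=\dim_{\F_p}H^j_{\et}(X_{\Kb},\F_p).
\]
Bhatt, Morrow and Scholze proved that $h^j_{\dR}(X)\geq h^j_{\et}(X)$ always holds \cite{BMS18}.
In low degrees the two numbers agree:

\begin{theorem}[\cite{FM87}, \cite{Kat87}, \cite{Car08}]\label{known}
Let $X$ be a smooth proper $\cO_K$-scheme. If $ej<p-1$, then $h^j_{\dR}(X)=h^j_{\et}(X)$.
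\end{theorem}

The unramified case goes back to Fontaine--Messing and Kato, and the general case is due to Caruso.
Min \cite{Min21} and Li--Liu \cite{LL23} revisited this range using Breuil--Kisin cohomology.
Li and Liu also showed that the specialization map
\[
\spe\colon H^{j+1}_{\et}(X_{\kb},\F_p)\to H^{j+1}_{\et}(X_{\Kb},\F_p)
\]
is injective when $ej<p-1$, and they analysed what can go wrong on the boundary $ej=p-1$.

The question we address is whether anything does go wrong there.
For $j=1$ the answer is known to be yes.
There are examples over $\Z_2$ and over ramified rings in \cite[\S2]{BMS18}, and with $e=p-1$ in \cite{LL23}.
They rest on a homomorphism of finite flat group schemes which degenerates on the special fibre.
This mechanism requires $e\geq p-1$, so it is not available over $\Z_p$ for odd $p$.
Over unramified rings, the closest result is Petrov's example of relative dimension $p+1$ whose special fibre has a non-degenerate Hodge--de Rham spectral sequence \cite{Pet23}.
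To our knowledge, the sharpness of Theorem \ref{known} has been open for every factorization $p-1=ej$ with $j>1$, and in particular in the original setting of Fontaine and Messing for every odd prime.
We prove that the bound is sharp for all these factorizations.

\begin{theorem}[Theorem \ref{main}]\label{intro-main}
Let $i$ be a positive divisor of $p-1$ with $ei\geq p-1$.
There is a smooth projective $\cO_K$-scheme $X$ of relative dimension $i+1$, with geometrically connected fibres, such that:
\begin{enumerate}
\item $h^i_{\dR}(X)>h^i_{\et}(X)$;
\item the torsion of $H^{i+1}_{\cris}(X_k/W(k))$ needs more generators than the torsion of $H^{i+1}_{\et}(X_{\Kb},\Z_p)$;
\item if $ei=p-1$, the specialization map is not injective in degree $i+1$.
\end{enumerate}
The differences in (1) and (2) can be made arbitrarily large.
\end{theorem}

The proof produces a morphism $Y\to B$ of smooth projective schemes which has a section on the special fibre but kills a class $z$ of degree $i+1$ on the generic fibre.
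As in \cite{BMS18}, the base $B$ comes from the Godeaux--Serre construction \cite{Ser58} for a group scheme $G$ of order $p$.
In place of a degenerating homomorphism, we use a representation of $G$ of rank $i$ which has a fixed vector only on the special fibre.
Its Euler class lies in degree $2i$, which is too large when $i>1$.
The main point is to lower the degree to $i+1$ by passing to a branched cover of degree $p$ of the associated lens space.
This makes $z$ a multiple of the Chern class of a line bundle, and we finish by extracting a $p$-th root of that line bundle.

In the unramified case we obtain the exact range, both in the degree and in the dimension.

\begin{corollary}[Corollary \ref{degrees}, Corollary \ref{dimensions}]
\leavevmode
\begin{enumerate}
\item The equality $h^j_{\dR}(X)=h^j_{\et}(X)$ holds for all smooth projective $\Z_p$-schemes $X$ if and only if $j\leq p-2$.
\item The least relative dimension of a smooth projective $\Z_p$-scheme for which it fails in some degree is $p$.
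\end{enumerate}
\end{corollary}

For instance, there is a threefold over $\Z_3$ with $h^2_{\dR}>h^2_{\et}$.
In degree two we also get the answer over every $K$: equality holds for all $X$ if and only if $2e<p-1$.
We do not determine the first degree of failure when $\lceil (p-1)/e\rceil$ does not divide $p-1$; see Remark \ref{left}.

In what follows, $R\subset\Kb$ is the strict henselization of $\cO_K$, so that its residue field $\kb$ is algebraically closed, and $\pi$ is a uniformizer of $\cO_K$.
Cohomology written without coefficients is \'etale cohomology with coefficients in $\F_p$.
Any finite diagram of $\Kb$-varieties is defined over an algebraically closed subfield which embeds in $\C$, so we may compute its cohomology topologically.
Projective spaces and bundles parametrize lines.

\section{Preliminaries}

This section introduces a numerical measure of the excess of crystalline torsion and gives a criterion for it to be positive.
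For a finitely presented module $M$ over a valuation ring, let $\tau(M)$ be the least number of generators of its torsion submodule.
Such a module is a finite direct sum of cyclic modules, so $\tau$ is additive in direct sums.

\begin{definition}
For a smooth proper scheme $X$ over $\cO_K$ or over $R$, put
\[
\delta_j(X)=\tau\bigl(H^j_{\cris}(X_{\kb}/W(\kb))\bigr)-\tau\bigl(H^j_{\et}(X_{\Kb},\Z_p)\bigr).
\]
\end{definition}

The crystalline and \'etale Betti numbers are equal, so the universal coefficient formula gives
\begin{equation}\label{uc}
h^j_{\dR}(X)-h^j_{\et}(X)=\delta_j(X)+\delta_{j+1}(X).
\end{equation}

Let $\cO^\flat$ be the tilt of the completed ring of integers of $\Kb$.
It is a valuation ring of characteristic $p$ with residue field $\kb$, and we write $C^\flat$ for its fraction field.
The only input from integral $p$-adic Hodge theory in the proof of Theorem \ref{intro-main} is the reduction modulo $p$ of $A_{\mathrm{inf}}$-cohomology.

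\begin{theorem}[{\cite[Theorem 1.8]{BMS18}}]\label{bms}
There is a contravariant functor $X\mapsto M(X)$ from smooth proper $R$-schemes to perfect complexes of $\cO^\flat$-modules, with natural isomorphisms
\[
M(X)\otimes^L_{\cO^\flat}\kb\simeq R\Gamma_{\dR}(X_{\kb}/\kb),\qquad
M(X)\otimes_{\cO^\flat}C^\flat\simeq R\Gamma_{\et}(X_{\Kb},\F_p)\otimes_{\F_p}C^\flat .
\]
\end{theorem}

The modules $M^j(X)=H^j(M(X))$ are finitely presented, and there are exact sequences
\begin{equation}\label{ucM}
0\to M^j(X)\otimes\kb\to H^j_{\dR}(X_{\kb}/\kb)\to \operatorname{Tor}_1^{\cO^\flat}(M^{j+1}(X),\kb)\to 0 .
\end{equation}

\begin{lemma}\label{delta}
We have $\delta_j(X)=\tau(M^j(X))$. In particular $\delta_j(X)\geq 0$.
\end{lemma}

\begin{proof}
The rank of $M^j(X)$ is $h^j_{\et}(X)$.
By \eqref{ucM}, the numbers $\tau(M^j(X))$ satisfy the same relation \eqref{uc} as the numbers $\delta_j(X)$.
Both sequences vanish for $j\ll0$, so they coincide.
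\end{proof}

\begin{proposition}\label{criterion}
Let $f\colon Y\to B$ be a morphism of smooth proper $R$-schemes.
Suppose that $f_{\kb}$ has a section and that $f^*\colon H^n(B_{\Kb})\to H^n(Y_{\Kb})$ is not injective.
Then $\delta_n(Y)>0$.
\end{proposition}

\begin{proof}
Let $N$ be the kernel of $f^*\colon M^n(B)\to M^n(Y)$.
By Theorem \ref{bms} and the hypothesis, $N\otimes C^\flat\neq0$.
Assume that $\delta_n(Y)=0$.
Then $M^n(Y)$ is torsion free, so the image of $f^*$ is free and $N$ is a direct summand of $M^n(B)$.
The section makes $f^*$ injective on de Rham cohomology, so $M^n(B)\otimes\kb\to M^n(Y)\otimes\kb$ is injective by \eqref{ucM}.
Hence $N\otimes\kb=0$, and Nakayama's lemma gives the contradiction $N=0$.
\end{proof}

The next two lemmas let us enlarge $\delta_n$ and then reduce the dimension.

\begin{lemma}\label{products}
Let $Y_1,\dots,Y_m$ be nonempty smooth proper $R$-schemes and let $n>0$.
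Then $\delta_n(Y_1\times\dots\times Y_m)\geq\sum_a\delta_n(Y_a)$.
If $\spe$ is not injective in degree $n$ for one factor, then it is not injective for the product.
\end{lemma}

\begin{proof}
Each factor has an $R$-point, because $R$ is strictly henselian.
These points give sections $s_a$ of the projections $\mathrm{pr}_a$ such that $\mathrm{pr}_b\circ s_a$ factors through $\Spec R$ for $a\neq b$.
Since $M^n(\Spec R)=0$, the module $\bigoplus_aM^n(Y_a)$ is a direct summand of $M^n$ of the product.
This proves the first claim.
The second holds because $\mathrm{pr}_a^*$ is injective and commutes with $\spe$.
\end{proof}

\begin{lemma}\label{cut}
Let $Y$ be a smooth projective $\cO_K$-scheme of relative dimension $d\geq n\geq 1$ with geometrically connected fibres.
There is a smooth closed subscheme $X\subset Y$ of relative dimension $n$, with geometrically connected fibres, such that $\delta_n(X)=\delta_n(Y)$ and $H^n(Y_{\kb})\to H^n(X_{\kb})$ is injective.
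\end{lemma}

\begin{proof}
By induction it suffices, when $d>n$, to find a subscheme of relative dimension $d-1$ with these properties.
Embed $Y$ in a projective space over $\cO_K$.
By Bertini's theorem (\cite{Poo04} if $k$ is finite), $Y_k$ has smooth hypersurface sections of arbitrarily large degree.
Lifting the equation gives a smooth divisor $X\subset Y$, whose fibres are geometrically connected since $d\geq2$.
Put $\cL=\cO(X_k)$.
By Serre vanishing and duality we may assume that
\[
H^q(Y_k,\Omega^a_{Y_k}\otimes\cL^{-s})=0\qquad (q<d,\ s\geq1,\ a\geq0).
\]
The sequences $0\to\Omega^{a-1}_{X_k}\otimes\cL^{-1}\to\Omega^a_{Y_k}|_{X_k}\to\Omega^a_{X_k}\to0$ and induction on $a$ show that $H^q(X_k,\Omega^a_{X_k}\otimes\cL^{-s})=0$ for $a+q<d-1$ and $s\geq1$.
The kernel of $\Omega^a_{Y_k}\to\Omega^a_{X_k}$ is an extension of $\Omega^{a-1}_{X_k}\otimes\cL^{-1}$ by $\Omega^a_{Y_k}\otimes\cL^{-1}$, so its $H^q$ vanishes for $a+q<d$.
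Therefore $h^j_{\dR}(X)=h^j_{\dR}(Y)$ for $j\leq d-2$, and $H^n(Y_k,\cO)\to H^n(X_k,\cO)$ is injective.

The Lefschetz hyperplane theorem gives $h^j_{\et}(X)=h^j_{\et}(Y)$ for $j\leq d-2$.
Now \eqref{uc} shows that $\delta_j(X)=\delta_j(Y)$ for $j\leq d-1$.
The last assertion follows because the Artin--Schreier sequence embeds $H^n(Y_{\kb})$ in $H^n(Y_{\kb},\cO)$.
\end{proof}

\section{A group scheme of order $p$ and two of its actions}

From here until the end of \S\ref{sec-main}, we fix a positive divisor $i$ of $p-1$ with $ei\geq p-1$, and we put $r=(p-1)/i$.
Thus $1\leq r\leq e$.

Since $\pi^r$ divides $p$, the classification of Tate and Oort \cite{TO70} provides a commutative group scheme
\[
H=\Spec R[t]/(t^p-\pi^rt)
\]
of order $p$ with unit section $t=0$.
Let $G$ be its Cartier dual and put $\Gamma=G(\Kb)\simeq\Z/p$.
If $r=e$, then $G$ is \'etale, and hence is the constant group $\Gamma$.

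A representation of $G$ is the same as a module over $\cO(H)=R[t]/(t^p-\pi^rt)$, and the action is trivial exactly when $t$ acts by zero.
As $t^i-\pi$ divides $t^{p-1}-\pi^r$, we have a representation
\[
V=R[t]/(t^i-\pi),
\]
free of rank $i$ over $R$.

\begin{lemma}\label{rep}
The group $\Gamma$ acts freely on $V_{\Kb}\setminus\{0\}$.
There is exactly one $G_{\kb}$-stable line $\ell\subset V_{\kb}$, and $G_{\kb}$ acts trivially on it.
\end{lemma}

\begin{proof}
The representation $V_{\Kb}$ is the sum of the characters of $\Gamma$ given by the roots of $t^i-\pi$ in $H(\Kb)$.
These characters are nontrivial, hence faithful.
The only one-dimensional submodule of $V_{\kb}=\kb[t]/(t^i)$ is spanned by $t^{i-1}$, and $t$ kills it.
\end{proof}

We use the following standard facts on quotients \cite[Expos\'e V]{SGA3}.
If $G$ acts on a projective $R$-scheme $P$, then $P/G$ is a projective $R$-scheme and $P\to P/G$ is finite.
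The points with trivial stabilizer form an open subscheme $P^\circ$, which is a $G$-torsor over an open subscheme of $P/G$.
If $P^\circ$ is smooth over $R$, then so is $P^\circ/G$, even when $G$ is not \'etale \cite[17.7.7]{EGA4}.
Since $G$ has prime order, a geometric point outside $P^\circ$ is fixed by all of $G$.
We also use repeatedly that an open subset of a proper $R$-scheme which contains the special fibre is the whole scheme.

Fix a generator $z$ of $H^{i+1}(\Gamma,\F_p)\simeq\F_p$.
For an \'etale $\Gamma$-torsor $\widetilde U\to U$, we write $z_U\in H^{i+1}(U)$ for the associated characteristic class.

The first action is a variant of the Godeaux--Serre construction; compare \cite{Ser58} and \cite[\S2]{BMS18}.

\begin{proposition}\label{base}
There is a smooth projective $R$-scheme $Z$, with geometrically connected fibres and a free $G$-action, such that the quotient $B=Z/G$ satisfies $z_{B_{\Kb}}\neq0$.
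\end{proposition}

\begin{proof}
Choose $m$ with $(p-1)m-1\geq i+1$, and let $P=\PP(\cO(H)^{\oplus m})\simeq\PP^{pm-1}_R$.
The stable lines in the special fibre are those killed by $t$, so $P_{\kb}\setminus P^\circ_{\kb}$ has dimension $m-1$.
Embed $P/G$ in a projective space, choose $m$ general hyperplanes over $\kb$, and lift them to $R$.
By Bertini's theorem they cut out a smooth projective $R$-scheme $B_1\subset P^\circ/G$ of relative dimension $(p-1)m-1$.
Its preimage $Z_1\subset P$ is a complete intersection and a $G$-torsor over $B_1$.
In particular $Z_{1,\Kb}$ is smooth.

Since $\Gamma$ has a fixed point on $P_{\Kb}$, the map $H^*(\Gamma,\F_p)\to H^*_\Gamma(P_{\Kb})$ is injective.
By the Lefschetz theorem, the pair $(P_{\Kb},Z_{1,\Kb})$ has no cohomology in degrees at most $i+1$, and the same then holds equivariantly.
So $H^{i+1}_\Gamma(P_{\Kb})\to H^{i+1}(B_{1,\Kb})$ is injective, and $z_{B_{1,\Kb}}\neq0$.

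The scheme $Z_1$ need not be smooth if $G$ is not \'etale.
To correct this, embed $G$ in a projective abelian scheme $A$ over $R$ by Raynaud's theorem \cite[Th\'eor\`eme 3.1.1]{BBM82}, and let $Z=Z_1\times^GA$ be the induced $A$-torsor over $B_1$.
It is smooth and projective with geometrically connected fibres, and $G\subset A$ acts freely on it.
The inclusion $Z_1\subset Z$ is equivariant, so $z_{B_{\Kb}}$ restricts to $z_{B_{1,\Kb}}\neq0$.
\end{proof}

The second action is on a cover of degree $p$ of $\PP(V)$.

\begin{proposition}\label{cover}
There is a finite flat $G$-equivariant morphism $D\to\PP(V)$ with the following properties.
\begin{enumerate}
\item The quotient $(D\times Z)/G$ by the diagonal action is smooth over $R$.
\item There is a point $o\in D(\kb)$ above $\ell$ which is fixed by $G_{\kb}$.
\item The variety $\bigl(D\times_{\PP(V)}(V\setminus\{0\})\bigr)_{\Kb}$ is smooth. It is $\Gamma$-equivariantly isomorphic to the complement of the origin in a hypersurface
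\begin{equation}\label{hyp}
w^p+a_1(v)w^{p-1}+\dots+a_p(v)=0
\end{equation}
of $V_{\Kb}\times\mathbb{A}^1$, where $\Gamma$ fixes $w$ and each $a_\nu$ is a $\Gamma$-invariant form of degree $\nu d$, for some $d>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $Q=\PP(V)/G=\Proj\,(\operatorname{Sym}V^\vee)^G$ and $Q^\circ=\PP(V)^\circ/G$.
By Lemma \ref{rep}, the only point of $Q_{\kb}$ outside $Q^\circ$ is the image of $\ell$.
Choose invariant forms $x_0,\dots,x_n$ of a common degree $d$ which define a closed immersion $Q\subset\PP^n_R$.
Let $\Lambda\subset\PP^{n+1}_R$ be the cone over $Q$ with its vertex removed, and call the new coordinate $w$.
Then $\Lambda$ is a line bundle over $Q$, and its restriction $\Lambda^\circ$ to $Q^\circ$ is smooth over $R$.

Let $v_0$ span $\ell$.
A general form $\overline F(X_0,\dots,X_n,w)$ of degree $p$ over $\kb$ satisfies three conditions:
the coefficient of $w^p$ is nonzero;
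the polynomial $\overline F(x(v_0),w)$ has $p$ distinct roots;
and the hypersurface $\overline F=0$ meets $\Lambda^\circ_{\kb}$ transversally.
The second condition is nonempty because $x(v_0)\neq0$, and the third is Bertini's theorem.
Scale $\overline F$ to be monic in $w$, and lift it to a form $F$ over $R$ which is monic in $w$.
Put
\[
Q'=\Lambda\cap\{F=0\},\qquad D=\PP(V)\times_QQ',
\]
with $G$ acting trivially on $Q'$.
The morphism $Q'\to Q$ is finite and flat of degree $p$.
Every $\kb$-point of $D$ above $\ell$ is fixed, which gives (2).

Let $Q'_1\subset Q'$ be the open subset where $Q'\to Q$ is \'etale.
Let $Q'_2\subset Q'$ be the open subset of points above $Q^\circ$ at which $Q'$ is smooth over $R$.
By the choice of $\overline F$, these two sets cover the special fibre, and so they cover $Q'$.
Above $Q'_1$, the scheme $D$ is \'etale over $\PP(V)$, so $D\times Z$ and its free quotient are smooth.
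Above $Q'_2$, the morphism $D\to Q'$ is a $G$-torsor.
There $(D\times Z)/G\to Q'$ is fppf locally a product with $Z$, and is therefore smooth.
This proves (1).

The same two open sets show that $D_{\Kb}$ is smooth, because $G_{\Kb}$ is \'etale.
The variety in (3) is a $\mathbb{G}_m$-torsor over $D_{\Kb}$, and it is defined by $F(x(v),w)=0$ and $v\neq0$.
The only solution of this equation with $v=0$ is the origin.
This proves (3).
\end{proof}

\section{Construction of the examples}\label{sec-main}

We now build a morphism $Y\to B$ to which Proposition \ref{criterion} applies.
The following topological lemma is where the degree $i+1$ comes from.

\begin{lemma}\label{link}
Let $\Gamma\simeq\Z/p$ act linearly on $\C^i$, freely away from the origin.
Let $\Sigma$ be the complement of the origin in a hypersurface of $\C^i\times\C$ of the form \eqref{hyp}, and assume that $\Sigma$ is smooth.
Then $z_{\Sigma/\Gamma}=0$ in $H^{i+1}(\Sigma/\Gamma,\F_p)$.
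\end{lemma}

\begin{proof}
Let $\lambda\in\mathbb{R}_{>0}$ act by $(v,w)\mapsto(\lambda v,\lambda^dw)$, and put
\[
S=\Sigma/(\mathbb{R}_{>0}\times\Gamma),\qquad L=(\C^i\setminus\{0\})/(\mathbb{R}_{>0}\times\Gamma).
\]
Both are closed oriented manifolds of dimension $2i-1$, and $S$ is homotopy equivalent to $\Sigma/\Gamma$.
If $i=1$, then $H^2(S)=0$ and we are done.
So assume that $i\geq2$.

The $\Gamma$-cover $\Sigma/\mathbb{R}_{>0}$ of $S$ is the link of an isolated hypersurface singularity of complex dimension $i$.
It is $(i-2)$-connected by \cite[Theorem 5.2]{Mil68}.
Hence $S$ is connected, and $H^{i-2}(\Gamma,\F_p)\to H^{i-2}(S)$ is an isomorphism.

The projection $(v,w)\mapsto v$ is a finite holomorphic map of degree $p$, so the induced map $S\to L$ has degree $p$.
It is therefore zero on $H^{2i-1}$ with $\F_p$-coefficients.
The $\Gamma$-cover of $S$ is pulled back from $L$, so $H^{2i-1}(\Gamma,\F_p)\to H^{2i-1}(S)$ is zero as well.

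Now let $y\in H^{i-2}(S)$.
Both $z_S$ and $y$ come from the cohomology of $\Gamma$, so their product in $H^{2i-1}(S)$ vanishes.
Poincar\'e duality gives $z_S=0$.
\end{proof}

Next we extract a $p$-th root of a line bundle without losing a given subvariety of the special fibre.
The construction is in the spirit of the covers of Bloch--Gieseker \cite{BG71} and Kresch--Vistoli \cite{KV04}, and the Bertini argument is that of \cite{KA79}.

\begin{lemma}\label{root}
Let $Y'$ be a smooth projective $R$-scheme of pure relative dimension $n$, and let $\cL$ be a line bundle on $Y'$.
Let $B_0\subset Y'_{\kb}$ be a smooth connected closed subvariety on which $\cL$ is trivial.
Then there are a smooth projective $R$-scheme $Y$ with geometrically connected fibres and a morphism $g\colon Y\to Y'$, such that $g^*\cL$ is the $p$-th power of a line bundle and the inclusion of $B_0$ lifts to $Y_{\kb}$.
\end{lemma}

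\begin{proof}
Put $b=\dim B_0$ and choose $m>2b$.
Let $\PP^m_R\subset\PP(E)$ be the $p$-th Veronese embedding, where $E$ is a free $R$-module.
In the projective bundle $\PP\bigl((E\otimes\cO_{Y'})\oplus(E\otimes\cL)\bigr)$ over $Y'$, consider the closed subscheme $J$ of points $[\alpha:\beta]$ such that both $\alpha$ and $\beta$ lie in the affine cone over $\PP^m$.
Let $T\subset J$ be the open subscheme where $\alpha\neq0$ and $\beta\neq0$.
Then $T$ is the $\mathbb{G}_m$-torsor
\[
\operatorname{Isom}\bigl(\cO(-p,0),\ \cL\otimes\cO(0,-p)\bigr)\longrightarrow Y'\times\PP^m\times\PP^m .
\]
Thus $T$ is smooth of relative dimension $n+2m+1$, and $\cL\simeq\cO(-1,1)^{\otimes p}$ on $T$.
The complement $J_{\kb}\setminus T_{\kb}$ consists of two copies of $Y'_{\kb}\times\PP^m$, so it has dimension $n+m$.
Fix a point of $\PP^m\times\PP^m$ over $\kb$.
A trivialization of $\cL|_{B_0}$ then lifts $B_0$ to a closed subvariety of $T_{\kb}$, which we again call $B_0$.

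Embed $J$ in a projective space over $R$, and let $I$ be the ideal sheaf of $B_0$ in the special fibre of that space.
Choose $s$ such that $I(s-1)$ is globally generated, and take $c=n+m+1$ general sections of $I(s)$.
Away from $B_0$, the sections of $I(s)$ define an immersion.
So the common zero locus of our $c$ sections misses $J_{\kb}\setminus T_{\kb}$ and meets $T_{\kb}\setminus B_0$ transversally.

Along $B_0$, their differentials are $c$ general members of a space of sections generating $\cN^\vee(s)$, where $\cN$ is the normal bundle of $B_0$ in $T_{\kb}$.
This bundle has rank $n+2m+1-b$.
Linear dependence at a given point is therefore a condition of codimension
\[
(n+2m+1-b)-c+1=m-b+1>b .
\]
Hence the differentials are independent at every point of $B_0$.

Lift the $c$ equations to $R$.
They cut out a closed subscheme of $J$ which lies in $T$, is smooth over $R$ by the Jacobian criterion, and contains $B_0$.
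Let $Y$ be its connected component containing $B_0$.
The fibres of $Y$ are geometrically connected because $R$ is strictly henselian.
\end{proof}

\begin{proposition}\label{morphism}
Let $B$ be as in Proposition \ref{base}.
There are a smooth projective $R$-scheme $Y$ with geometrically connected fibres and a morphism $f\colon Y\to B$, such that $f_{\kb}$ has a section and $f^*z_{B_{\Kb}}=0$.
\end{proposition}

\begin{proof}
Take $D$ and $o$ from Proposition \ref{cover}, and put $Y'=(D\times Z)/G$.
This is a smooth projective $R$-scheme of pure relative dimension, with a projection $f'\colon Y'\to B$.
The tautological bundle $\cO_{\PP(V)}(-1)$ is $G$-linearized, so its pullback to $D\times Z$ descends to a line bundle $\cL$ on $Y'$.

We first look at the special fibre.
The subvariety $B_0=(\{o\}\times Z_{\kb})/G_{\kb}$ is the image of a section of $f'_{\kb}$.
The bundle $\cL|_{B_0}$ is associated with the character of $G_{\kb}$ on $\ell$, so it is trivial by Lemma \ref{rep}.

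Now we look at the geometric generic fibre.
Let $\Sigma$ be the variety in Proposition \ref{cover}(3).
The complement of the zero section in $\cL_{\Kb}$ is $U=(\Sigma\times Z_{\Kb})/\Gamma$.
The torsor $\Sigma\times Z_{\Kb}\to U$ is pulled back both from $B_{\Kb}$ and from $\Sigma/\Gamma$.
By Lemmas \ref{rep} and \ref{link}, the class $f'^*z_{B_{\Kb}}$ therefore vanishes on $U$.
The Gysin sequence of the $\mathbb{G}_m$-torsor $U\to Y'_{\Kb}$ gives
\begin{equation}\label{divisible}
f'^*z_{B_{\Kb}}=c_1(\cL)\cup\kappa\qquad\text{for some }\kappa\in H^{i-1}(Y'_{\Kb}),
\end{equation}
where we have trivialized the Tate twist over $\Kb$.

Apply Lemma \ref{root} to $(Y',\cL,B_0)$ and put $f=f'\circ g$.
The lift of $B_0$ is a section of $f_{\kb}$.
Since $g^*\cL$ is a $p$-th power, its Chern class with $\F_p$-coefficients is zero.
So $f^*z_{B_{\Kb}}=0$ by \eqref{divisible}.
\end{proof}

\begin{theorem}\label{main}
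Let $i$ be a positive divisor of $p-1$ with $ei\geq p-1$, and let $N\geq1$.
There is a smooth projective $\cO_K$-scheme $X$ of relative dimension $i+1$, with geometrically connected fibres, such that
\[
\delta_{i+1}(X)\geq N\qquad\text{and}\qquad h^i_{\dR}(X)\geq h^i_{\et}(X)+N .
\]
If $ei=p-1$, we can moreover arrange that $\spe\colon H^{i+1}(X_{\kb})\to H^{i+1}(X_{\Kb})$ is not injective.
\end{theorem}

\begin{proof}
Let $f\colon Y\to B$ be as in Proposition \ref{morphism}.
As $z_{B_{\Kb}}\neq0$, Proposition \ref{criterion} gives $\delta_{i+1}(Y)\geq1$.

Suppose that $ei=p-1$.
Then $r=e$, and $Z\to B$ is an \'etale $\Gamma$-torsor over $R$.
So we have a class $z_{B_{\kb}}$ with $\spe(z_{B_{\kb}})=z_{B_{\Kb}}$, and in particular $z_{B_{\kb}}\neq0$.
The class $f^*z_{B_{\kb}}$ is nonzero because $f_{\kb}$ has a section, and its specialization is $f^*z_{B_{\Kb}}=0$.
Thus $\spe$ is not injective on $H^{i+1}(Y_{\kb})$ in this case.

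It remains to descend to $\cO_K$ and to adjust the dimension.
The scheme $Y$ has a smooth projective model over the ring of integers of a finite unramified Galois extension of $K$.
Let $Y''$ be the Weil restriction of this model to $\cO_K$.
It is smooth and projective, and $Y''_R$ is the product of the Galois conjugates of $Y$.
In particular its fibres are geometrically connected, of dimension at least $\dim B_{\kb}\geq i+1$.
By Lemma \ref{products}, the $N$-th power of $Y''$ has $\delta_{i+1}\geq N$, and its specialization map is not injective in degree $i+1$ if $ei=p-1$.
Lemma \ref{cut} with $n=i+1$ gives a subscheme $X$ of relative dimension $i+1$ with the same two properties.
Finally, \eqref{uc} and Lemma \ref{delta} give $h^i_{\dR}(X)-h^i_{\et}(X)\geq\delta_{i+1}(X)\geq N$.
\end{proof}

\section{Applications}

We combine Theorem \ref{main} with the known positive results.

\subsection{The range of degrees}

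\begin{corollary}\label{degrees}
Let $j\geq1$. Assume that $e$ divides $p-1$, or that $j$ divides $p-1$, or that $j\leq2$.
Then $h^j_{\dR}(X)=h^j_{\et}(X)$ holds for all smooth projective $\cO_K$-schemes $X$ if and only if $ej<p-1$.
\end{corollary}

\begin{proof}
One implication is Theorem \ref{known}.
Suppose that $ej\geq p-1$.
Under each of the assumptions, one of the numbers $(p-1)/e$, $j$ and $1$ is a divisor $i$ of $p-1$ with $i\leq j$ and $ei\geq p-1$.
Take $X$ from Theorem \ref{main} for this $i$, and let $E$ be an elliptic curve over $\cO_K$.
We have $h^a_{\dR}(X)\geq h^a_{\et}(X)$ for all $a$, with strict inequality for $a=i$.
The K\"unneth formula then shows that $X\times E^{j-i}$ has $h^j_{\dR}>h^j_{\et}$.
\end{proof}

\begin{remark}\label{left}
For arbitrary $K$, the same argument shows that the first degree of failure lies between $\lceil(p-1)/e\rceil$ and the least divisor of $p-1$ which is at least $(p-1)/e$.
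We do not know its value when these two numbers differ.
\end{remark}

\subsection{The range of dimensions}

\begin{corollary}\label{dimensions}
Assume that $e$ divides $p-1$.
The least relative dimension of a smooth projective $\cO_K$-scheme $X$ with $h^j_{\dR}(X)\neq h^j_{\et}(X)$ for some $j$ is $(p-1)/e+1$.
\end{corollary}

\begin{proof}
Theorem \ref{main} gives an example of this dimension.
Let $X$ have pure relative dimension $d\leq(p-1)/e$.
Theorem \ref{known} gives equality for $j<d$, and Poincar\'e duality gives it for $j>d$.
By \eqref{uc}, the alternating sums of the $h^j_{\dR}(X)$ and of the $h^j_{\et}(X)$ agree.
So equality holds for $j=d$ too.
\end{proof}

\subsection{Breuil--Kisin cohomology}

Let $\mathfrak{S}=W(k)[[u]]$, and let $R\Gamma_{\mathfrak{S}}(X)$ be the Breuil--Kisin cohomology of \cite{BMS19}.
Li and Liu proved that $H^n(R\Gamma_{\mathfrak{S}}(X)\otimes^L_{\Z}\F_p)$ has no $u$-torsion if $e(n-1)<p-1$ \cite{LL23}.
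This fails at every point of the boundary.

\begin{corollary}
If $e(n-1)=p-1$, there is a smooth projective $\cO_K$-scheme $X$ of relative dimension $n$ such that $H^n(R\Gamma_{\mathfrak{S}}(X)\otimes^L_{\Z}\F_p)$ has nonzero $u$-torsion.
In particular, $u$-torsion occurs over $\Z_p$ in degree $p$.
\end{corollary}

\begin{proof}
By \cite[Theorem 1.2]{BMS19}, the complex $M(X_R)$ is the base change of $R\Gamma_{\mathfrak{S}}(X)\otimes^L_{\Z}\F_p$ along an injective local homomorphism $k[[u]]\to\cO^\flat$.
Such a homomorphism is flat.
If the module in the statement were torsion free, then $M^n(X_R)$ would be free, and $\delta_n(X)=0$ by Lemma \ref{delta}.
So it suffices to take $X$ from Theorem \ref{main} with $i=n-1$.
\end{proof}

\end{document}
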